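\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\st}{\mathfrak{s}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\lo}{\longrightarrow}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inte}{int}
\renewcommand{\labelenumi}{$(\roman{enumi})$}

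\begin{document}

\title{Symplectic cohomology and algebraic loops of affine complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the symplectic cohomology of a smooth affine complete intersection $X$ from its equations. Over any field it is isomorphic to the semi-infinite Borel--Moore homology of the algebraic loop space $X(\C(\!(t)\!))$. At each finite level the isomorphism holds over $\Z$, with the action of a Reeb orbit corresponding to the pole order of a loop. Nothing is assumed about $X$ at infinity. It follows that Galois conjugate complete intersections have isomorphic symplectic cohomology. The proof counts Floer half cylinders with non-Lagrangian boundary conditions of Hardy space type.
\end{abstract}

\maketitle

\section{Introduction}

Let $F:\C^N\lo\C^c$ be a polynomial map with regular value $0$, and let $X=F^{-1}(0)$ have dimension $n=N-c\geq1$. For large $\varrho$ the set $X_\varrho=X\cap\{|z|\leq\varrho\}$ is a Liouville domain with completion $X$. We write $SH^*_a(X_\varrho)$ for its symplectic cohomology truncated at Reeb period $a$, and $SH^*(X)$ for the direct limit as $a\to\infty$.

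Let $L^kX$ be the space of Laurent series $\gamma\in t^{-k}\C[[t]]^N$ with $F(\gamma)=0$. The union $LX$ of these spaces is the {\bf algebraic loop space}. We approximate $L^kX$ by the affine varieties
\begin{equation}\label{Z}
Z(k,M,l):=\Big\{\gamma=\sum_{-k\leq j<l}\gamma_jt^j\ \Big|\ \gamma_j\in\C^N,\ F(\gamma)\equiv0 \bmod t^M\Big\}
\end{equation}
and define the {\bf semi-infinite homology} by
\begin{equation}\label{semi}
H_j(L^kX):=H^{BM}_{j+2(Nl-cM)}\big(Z(k,M,l)\big),\qquad H_j(LX):=\varinjlim_k H_j(L^kX).
\end{equation}
Here $l\gg M\gg k$, and the choice of $l$ and $M$ does not matter. We prove the following.

\begin{mainthm}[Main Theorem]\label{main}
Let $X$ be a smooth affine complete intersection.
\begin{enumerate}
\item Take coefficients in $\Z$ or in a field. For every $K$ and all sufficiently large $\varrho$ there are isomorphisms
$$SH^j_{(k+\frac12)\pi\varrho^2}(X_\varrho)\cong H_{-j}(L^kX),\qquad 0\leq k\leq K,\quad j\in\Z,$$
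which identify the continuation maps with the maps induced by $L^kX\subset L^{k+1}X$.
\item Over any field, $SH^j(X)\cong H_{-j}(LX)$ for all $j\in\Z$.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{galois}
Let $X^g$ be obtained by applying a field automorphism $g$ of $\C$ to the coefficients of $F$. Then $SH^*(X)\cong SH^*(X^g)$ as graded vector spaces over any field. The integral groups in Theorem \ref{main}$(i)$ are also the same for $X$ and $X^g$.
\end{maincor}

The varieties $X$ and $X^g$ need not be homotopy equivalent. Complements of line arrangements are affine hypersurfaces, and conjugate ones can have different fundamental groups \cite{artal}.

The problem behind Theorem \ref{main} is to describe the symplectic cohomology of an affine variety within algebraic geometry. One approach starts from a normal crossings compactification. P.~Seidel \cite{seidel} and M.~McLean \cite{growth} used it to bound the growth of $SH^*$. S.~Ganatra and D.~Pomerleano \cite{GP} constructed a spectral sequence from the cohomology of the boundary strata and gave conditions under which it degenerates. For a smooth divisor, under monotonicity assumptions, L.~Diogo and S.~Lisi \cite{DL} expressed the differential through Gromov--Witten invariants. In general the differentials of this approach remain counts of holomorphic curves.

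A second approach is to replace smooth loops by algebraic ones. For toric varieties it goes back to A.~Givental \cite{givental}, see also \cite{AK}. For hypersurface singularities Seidel asked how arcs are related to the Floer cohomology of the monodromy \cite[Remark 2.7]{denef}. This led to a conjecture \cite{BBLN}, of which McLean has announced a proof \cite{talk}. In the same lectures he suggests that arc spaces should govern other Floer groups too. The space $LX$ and the renormalization of its dimension are studied in \cite{KV} and \cite{drinfeld}. We also mention the recent preprint \cite{budur} on loops and mirrors, whose definitions we have not compared with ours.

Theorem \ref{main} carries out the second approach for symplectic cohomology, and it uses no compactification. It covers all smooth affine varieties with algebraically stably trivial tangent bundle, see Section \ref{alg}. We do not treat other affine varieties or the product. Part $(ii)$ is deduced from $(i)$ by counting dimensions, and we do not claim it over $\Z$.\\

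Our tool is the boundary value problem of M.~Hecht \cite{hecht}. To compare the Morse and Floer complexes of a Hamiltonian on a torus, he counts {\bf hybrid type curves}. These are Floer half cylinders whose boundary loop lies on a submanifold modelled on a Hardy space. Hybrid problems with Lagrangian boundary conditions appear earlier in \cite{AS}, and conditions like Hecht's were used for domains in $\R^{2n}$ in \cite{AKang} and \cite{GR}.

The space $t^l\C[[t]]^N$, which is discarded in \eqref{Z}, is the formal version of a Hardy space. We therefore choose a Morse function on a neighborhood of the singular variety $Z(k,M,l)$ and count half cylinders whose boundary loop lies in
$$\WW^u(p)+\{\text{Fourier modes}\geq l\}.$$
This gives a chain map $\Phi$ from the Morse complex to the Floer complex. It is a relative of the map of \cite{PSS} and of its versions with tangency or jet conditions in \cite{GP} and \cite{talk}.

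In \cite{hecht} the two complexes have the same generators and the chain map is triangular. Here the generators are unrelated. We construct an inverse $\Psi$ by counting half cylinders of the opposite direction, with boundary loop in
$$\WW^s(q)+\{\text{Fourier modes}<-k\}.$$
These curves are holomorphic on a long annulus next to the boundary, and this forces the boundary loop to be nearly algebraic. To make sense of both conditions we extend the Floer equation from $X$ to an open subset of $\C^N$, in such a way that $F(u)$ solves a linear equation. The composition $\Phi\circ\Psi$ is computed by a linear homotopy of boundary conditions, which we borrow from the gluing theory of Bauer--Furuta invariants \cite{manolescu}.

\section{The Morse complex of the loop space}

In this section we show that \eqref{semi} is well defined and represent it by finite dimensional Morse complexes.

\subsection{The algebraic setting}\label{alg}

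A smooth affine variety with stably trivial tangent bundle is a complete intersection. Indeed, after adding coordinates the conormal module $I/I^2$ of an embedding is free. By Nakayama's lemma, lifts of a basis generate $I$ once some $g\in1+I$ is inverted. We then add a variable $y$ and the equation $yg=1$.

The components $F_i$ and the maximal minors of $dF$ have no common zero. By the Nullstellensatz and Cramer's rule there are polynomials $q_i$ and a polynomial $N\times c$ matrix $R$ with
\begin{equation}\label{null}
dF\cdot R=\Big(1+\sum_iq_iF_i\Big)\mathrm{Id}.
\end{equation}
Let $d\geq1$ bound the degrees of $F$, $R$ and the $q_i$. If $l\geq M+dk$, then the class of $F(\gamma)$ modulo $t^M$ depends only on the class of $\gamma\in t^{-k}\C[[t]]^N$ modulo $t^l$. In particular
\begin{equation}\label{lstab}
Z(k,M,l+1)=Z(k,M,l)\times\C^N .
\end{equation}
The dependence on $M$ is governed by a form of Hensel's lemma.

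\begin{lem}\label{hensel}
Let $M>3dk$ and $l>M+dk$. Then
$$Z(k,M+1,l)\times\C^c\lo Z(k,M,l),\qquad(\gamma,e)\mapsto\gamma':=\gamma+t^MR(\gamma)e \bmod t^l,$$
is an isomorphism.
\end{lem}
\begin{proof}
The coefficient of $t^j$ in $t^MR(\gamma)e$ involves only the $\gamma_i$ with $i<j$. For fixed $e$ the map $\gamma\mapsto\gamma'$ is therefore an automorphism of the space of truncated series, and its inverse is polynomial in $(\gamma',e)$. Taylor's formula and \eqref{null} give
$$F(\gamma')\equiv F(\gamma)+t^M\Big(1+\sum_iq_i(\gamma)F_i(\gamma)\Big)e\mod t^{M+1},$$
because the higher terms have order at least $2M-3dk>M$. Since $t^Mq_i(\gamma)$ has positive order, $F(\gamma')-t^Me$ is congruent to $(\mathrm{Id}+O(t))F(\gamma)$. Hence $F(\gamma)\equiv0$ if and only if $F(\gamma')\equiv t^Me$, both modulo $t^{M+1}$.
\end{proof}

Pulling back along the projections given by \eqref{lstab} and Lemma \ref{hensel} identifies the groups \eqref{semi} for different $l$ and $M$. These identifications commute with each other, since the map of the lemma commutes with truncation. Both product decompositions respect the closed inclusions $Z(k,M,l)\subset Z(k+1,M,l)$. So proper push-forward defines the direct system in \eqref{semi}.

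From now on we fix $K\geq0$ and put
$$M:=3d(K+1)+1,\qquad l:=M+dK,\qquad\mu:=M-\tfrac12,\qquad\tau_k:=k+\tfrac12 .$$
For $0\leq k\leq K$ let $\J_k$ be the space of Laurent polynomials $\sum_{-k\leq j<l}\gamma_jt^j$, with the Euclidean norm of the coefficients. We abbreviate $Z_k:=Z(k,M,l)\subset\J_k$.

\subsection{The boundary operators}\label{morse}

The constant $r_0\in(0,\frac13)$ below depends only on $F$ and $K$. It is chosen in Proposition \ref{apriori}.

\begin{defn}\label{stage}
A {\bf stage} $\st$ of level $k$ consists of the following.
\begin{enumerate}
\item A radius $0<r\leq r_0$. We put $\Lambda:=2(3/r)^{K+l}$ and $B:=2(3/r)^{K+l+1}$.
\item A number $0<\rho<\min(r/100,\Lambda^{-2})$ such that
\begin{equation}\label{seam}
|F(z)|\leq r\rho^{\mu}
\end{equation}
whenever $|z-\gamma(t)|\leq(B+3)\rho^l$ for some $|t|=\rho$ and some $\gamma\in Z_k$ with $|\gamma|\leq2\Lambda$.
\item A compact neighborhood $\Nc$, with smooth boundary, of $Z_k\cup\Ec$ in the sphere $\J_k\cup\{\infty\}$, where $\Ec:=\{|\gamma|\geq\Lambda\}\cup\{\infty\}$. We require that each $\gamma\in\Nc$ with $|\gamma|\leq\Lambda/2$ has distance at most $\rho^{l+K}$ from $Z_k$.
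\item A Morse function $\Nc\setminus\inte\Ec\lo[0,1]$ whose regular level sets at $0$ and $1$ are $\p\Ec$ and $\p\Nc$, and a Morse--Smale metric. We require the stable manifolds to be transverse to all $\J_{k'}$ with $k'\leq k$.
\end{enumerate}
\end{defn}

Stages exist for every $r$. In $(ii)$ we have $|F(z)|\leq C(\rho^M+\rho^{l-dK})=2C\rho^{\mu+1/2}$ with $C$ independent of $\rho$, so every small $\rho$ will do. In $(iii)$ we take a small neighborhood, and $(iv)$ is a generic condition.

Let $\WW^u(p)$ and $\WW^s(p)$ be the unstable and stable manifolds of the negative gradient flow. Counting flow lines defines the {\bf Morse complex} $C_*(\st)$, whose homology is $H_*(\Nc,\Ec)$, see \cite{schwarz}.

Let $\st'$ be a second stage, of level $k'\leq k$, with data $r',\rho',\Nc',\dots$. As $r'\to0$, the set $\Nc'$ enters every neighborhood of $Z_{k'}\cup\{\infty\}$. So for small $r'$ we have
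\begin{equation}\label{nested}
3r'\leq\rho/100,\qquad\Nc'\subset\inte\Nc,\qquad\Ec'\subset\inte\Ec .
\end{equation}
For generic Morse data of $\st'$ the intersections $\WW^u(p')\cap\WW^s(q)$ are transverse in $\J_k$. Counting them gives the usual chain map
$$I:C_*(\st')\lo C_*(\st),$$
which induces the map on homology given by the inclusion of pairs.

\section{The Floer complex in the ambient setup}

We now write the Floer equation of $X$ as a perturbation of a linear equation in $\C^N$. Throughout, $\mS^1=\R/2\pi\Z$ and $\db=\p_s+i\p_\theta$.

\subsection{The setup}

Where $dF(z)$ is onto, let $\Pi_z$ be the orthogonal projection to its kernel and $dF(z)^\dagger$ its right inverse with image $(\ker dF(z))^\perp$. We put $V:=dF^\dagger F$.

\begin{lem}\label{tube}
For small $\varepsilon>0$ the following holds on $U:=\{|F(z)|<\varepsilon(1+|z|)^{-d-1}\}$. The map $dF$ is onto, $|V|\leq1$, and for each $\eta>0$ there is $C_\eta$ with
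\begin{equation}\label{radial}
|z-\Pi_zz|\leq\eta|z|+C_\eta .
\end{equation}
\end{lem}
\begin{proof}
For small $\varepsilon$ the scalar in \eqref{null} has modulus at least $\frac12$ on $U$. Hence $dF$ is onto and $\|dF^\dagger\|\leq C(1+|z|)^d$. Decreasing $\varepsilon$ gives $\|dF^\dagger\|\,|F|\leq1$.

Suppose that $|z-\Pi_zz|\geq\eta|z|$ on an unbounded subset of $U$. By the curve selection lemma \cite{BCR} this inequality holds along a curve in $U$ given, for large real $x$, by a convergent series $z(x)=z_0x^m+z_1x^{m-1}+\dots$ with $m>0$ and $z_0\neq0$. Then $xz'=mz+o(|z|)$ and $|x(F\circ z)'|\leq C|F\circ z|$. So $(1-\Pi_z)xz'=dF^\dagger\,x(F\circ z)'$ is bounded, and $(1-\Pi_z)z=o(|z|)$. This is a contradiction.
\end{proof}

For each $k\leq K$ we shall fix a smooth, compactly supported $h_k:\mS^1\times\C^N\lo\R$ with $|\nabla h_k|\leq1$.

\begin{defn}\label{datum}
A {\bf datum} on a closed interval $T$ of length at least $3$ consists of smooth functions $\sigma(s)\in[0,1]$, $b(s)$, $\tau(s)$, $h(s,\theta,z)$ and $\nu(s,\theta)\in\C^N$. With $t:=e^{b(s)+i\theta}$ we require:
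\begin{enumerate}
\item $b'=1-\sigma$ and $|t|\leq3r_0$.
\item $\sigma=0$ within distance $1$ of each finite endpoint. Near each infinite end, $\sigma=1$ and $\nu=0$.
\item $\tau$ is nondecreasing. The pair $(\tau,h)$ equals $(\tau_{k'},h_{k'})$ to the left and $(\tau_k,h_k)$ to the right of a unit interval, called the {\bf transition interval}.
\item $h$ has compact support in $z$, $|\nabla h|\leq1$ and $|\nu|\leq|t|^{2M}$.
\end{enumerate}
A {\bf solution} is a smooth map $u:T\times\mS^1\lo\C^N$ which sends $\supp\sigma\times\mS^1$ to $U$, satisfies
\begin{equation}\label{eq}
\db u=\sigma\big(\Pi_u(\tau u+\nabla h)-\mu V(u)+\nu\big),
\end{equation}
and converges at each infinite end to an $s$-independent solution in $U$, called an {\bf orbit}.
\end{defn}

Where $\sigma=0$, a solution is a holomorphic function of $t$. Define a weight $\varpi(s)$ by $\varpi'=\tau b'\varpi$ and by $\varpi=|t|^{\tau_k}$ to the right of the transition interval. Then
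\begin{equation}\label{weight}
|t|^{K+1/2}\leq\varpi\leq(3r_0)^{1/2}.
\end{equation}
For $\tilde u:=\varpi u$ and $\tilde w:=|t|^{-\mu}F(u)$, equation \eqref{eq} gives the two {\bf basic identities}
\begin{align}
\db\tilde u-\tau\tilde u&=\sigma\varpi\big(\tau(\Pi_uu-u)+\Pi_u\nabla h-\mu V(u)+\nu\big),\label{equ}\\
\db\tilde w+\mu\tilde w&=\sigma|t|^{-\mu}dF(u)\nu .\label{eqw}
\end{align}

\subsection{A linear estimate}

For a loop $x=\sum x_je^{ij\theta}$ let $\|x\|^2=\sum|x_j|^2$, and let $P_{<a}$, $P_{>a}$ be the projections to the modes $j<a$ and $j>a$. For a map $E$ on $T\times\mS^1$ let $\|E\|_*$ be the supremum of its $L^4$-norms on subcylinders of length $1$. We call the boundary circles over $\min T$ and $\max T$ the {\bf bottom} and the {\bf top}. The boundary loops of a map $w$ are denoted by $w_{\rm bot}$ and $w_{\rm top}$, and are set to zero at infinite ends.

\begin{lem}\label{linear}
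Let $a:T\lo[-M,K+1]$ be smooth and nondecreasing. Assume that it equals $a_-\in\Z+\frac12$ to the left and $a_+\in\Z+\frac12$ to the right of a unit interval. Let $w$ be smooth and bounded with $\db w-aw=E$. Then, with $C$ depending only on $K$ and $M$,
\begin{equation}\label{half}
\begin{aligned}
\|P_{<-a_+}w(s)\|&\leq\|P_{<-a_+}w_{\rm bot}\|+C\|E\|_*,\\
\|P_{>-a_-}w(s)\|&\leq\|P_{>-a_-}w_{\rm top}\|+C\|E\|_* .
\end{aligned}
\end{equation}
Moreover the quantity
\begin{equation}\label{full}
C\big(\|E\|_*+\|P_{<-a_-}w_{\rm bot}\|+\|P_{>-a_+}w_{\rm top}\|\big)
\end{equation}
bounds $\|w(s)\|$ for all $s$. It also bounds the $W^{1,4}$-norm and the supremum of $w$ on each unit subcylinder at distance at least $1$ from the boundary.
\end{lem}
\begin{proof}
The Fourier coefficients satisfy $w_j'=(j+a)w_j+E_j$. For $j<-a_+$ we have $j+a\leq-\frac12$, and we integrate forward from the bottom. For $j>-a_-$ we have $j+a\geq\frac12$, and we integrate backward from the top. An infinite end contributes nothing, because $w$ is bounded. This proves \eqref{half}.

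Finitely many modes remain. For these we integrate forward to the left of the unit interval and backward to its right, and we use Gronwall's inequality on the interval itself. This bounds $\|w(s)\|$. Interior estimates for $\db$ now bound $w$ successively in $H^1$, $L^4$, $W^{1,4}$ and $C^0$.
\end{proof}

\subsection{The Floer complex}\label{floer}

Consider data with $T=\R$, $\sigma\equiv1$ and $\nu=0$. By \eqref{eqw} and Lemma \ref{linear}, all solutions and all orbits lie in $X$. There \eqref{eq} becomes
$$\p_su+i(\p_\theta u+X_H)=0,\qquad H=\big(\tfrac{\tau}{2}|z|^2+h\big)\big|_X,\qquad X_H=i\nabla H .$$
This is the usual Floer equation in the coordinates $(-s,-\theta)$. By \eqref{radial}, \eqref{equ} and Lemma \ref{linear} we have $\sup|u|\leq C(\eta\sup|u|+C_\eta+1)$. Taking $\eta$ small, we see that all solutions lie in a ball depending only on $F$ and $K$.

By \cite[Theorem 5.1]{FHS} we can choose $h_k$ so that all orbits of $(\tau_k,h_k)$ are nondegenerate and all Floer cylinders in $X$ are regular. We obtain the {\bf Floer complex} $CF^*(k)$, with cohomology $HF^*(k)$. Its differential counts cylinders with input at $s=-\infty$. Generic data of this kind with $k'\leq k$ define the continuation maps $\kappa:CF^*(k')\lo CF^*(k)$. For $k'=k$ they induce the identity.

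The degree $|x|$ of an orbit is computed with the volume form $\Omega$ on $X$ given by $\Omega\wedge dF_1\wedge\dots\wedge dF_c=dz_1\wedge\dots\wedge dz_N$. It is normalized to be the Morse index for small Hamiltonians. For signs and the other standard constructions we follow \cite{abouzaid}.

\begin{prop}\label{compare}
For large $\varrho$ there are isomorphisms $HF^*(k)\cong SH^*_{\tau_k\pi\varrho^2}(X_\varrho)$, $0\leq k\leq K$, which commute with the continuation maps.
\end{prop}
\begin{proof}
The Liouville form is $\frac12\langle iz,\cdot\rangle$ and its Liouville field is $Y=\frac12\Pi_zz$. In this proof $o(\cdot)$ refers to $\varrho\to\infty$. By \eqref{radial} we have $\Pi_zz=z+o(\varrho)$ on $X_\varrho$. In particular $Y$ is transverse to $\p X_\varrho$.

Let $y$ be the cylindrical coordinate, so that $y=1$ on $\p X_\varrho$ and $dy(Y)=y$. On $\p X_\varrho$ the functions $\frac12|z|^2$ and $\frac12\varrho^2y$ agree, and their gradients are $\Pi_zz$ and $\varrho^2\Pi_zz/|\Pi_zz|^2$. Interpolating in a thin collar gives a function $H^\varrho$ which equals $\frac12|z|^2$ off the collar, equals $\frac12\varrho^2y$ near the boundary, and satisfies $\nabla H^\varrho=z+o(\varrho)$.

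On $\p X_\varrho$ define $J$ to be $i$ on the contact distribution, and put $JY=\varrho^2|\Pi_zz|^{-2}\,iY$. Then $JY$ is $\varrho^2/4$ times the Reeb field. We extend $J$ to a compatible structure which is cylindrical near the boundary, equals $i$ off a thin collar, and satisfies $J=i+o(1)$.

Now $(\tau H^\varrho+h,J)$ are standard Floer and continuation data for $X_\varrho$. Near the boundary, the time $2\pi$ flow of $\tau H^\varrho$ is the Reeb flow for time $\tau\pi\varrho^2$. Any of their orbits or finite energy cylinders in $X_\varrho$ satisfies
$$|\db u-\tau u|\leq o(1)\,(\varrho+|\p_\theta u|).$$
We apply Lemma \ref{linear}, absorb the term $\|\p_\theta u\|_*$, and find $\sup|u|=o(\varrho)$. For $s$-independent $u$ this shows that $\tau_k\pi\varrho^2$ is not a Reeb period. By the maximum principle all cylinders in the completion then lie in $X_\varrho$, and hence in $X_{\varrho/2}$, where the two sets of data agree. The solutions defining $CF^*(k)$ and $\kappa$ also lie in $X_{\varrho/2}$ for large $\varrho$. So the complexes and the continuation maps coincide.
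\end{proof}

\section{The isomorphism}

In this section $\st$ and $\st'$ are stages of levels $k\geq k'$ which satisfy \eqref{nested}.

\subsection{Moduli spaces of hybrid type curves}

On a boundary circle $|t|=\rho$ we expand a solution as $\sum u_jt^j$ and split it as
$$u=u^-+\jet(u)+u^+,\qquad u^-=\sum_{j<-k}u_jt^j,\quad\jet(u)\in\J_k,\quad u^+=\sum_{j\geq l}u_jt^j .$$
On a circle $|t|=\rho'$ we do the same with $k'$ in place of $k$.

We say that a datum has {\bf radius} $r$ if $\supp\sigma$ and the transition interval lie in $\{r/3\leq|t|\leq3r\}$. We use two particular data.

The {\bf rising datum} of $\st$ lives on a positive half cylinder with bottom $|t|=\rho$. It has $(\tau,h)\equiv(\tau_k,h_k)$. The function $\sigma$ rises from $0$ to $1$ on an interval of length $\frac12$, after which $|t|=r$.

The {\bf falling datum} lives on a negative half cylinder with top $|t|=\rho$. It starts with $\sigma=1$ and $|t|=r'$. Then $(\tau,h)$ passes from level $k'$ to level $k$, and directly afterwards $\sigma$ falls to $0$ on an interval of length $\frac12$.

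We consider five boundary value problems.
\begin{itemize}
\item[(P1)] $v$ solves the rising datum, with $v^-=0$ and $\jet(v)\in\Nc$.
\item[(P2)] $u$ solves the falling datum, with $u^+=0$ and $|\jet(u)|\leq\Lambda$.
\item[(P3)] $u$ solves the falling datum, $v$ solves the rising datum, and for some $\lambda\in[0,1]$
$$v^-=\lambda u^-,\qquad\jet(u)=\jet(v),\qquad u^+=\lambda v^+ .$$
\item[(P4)] $u$ solves a datum of radius $r'$, from level $k'$ to level $k$, on a finite cylinder with bottom $|t|=\rho'$ and top $|t|=\rho$. At the bottom it satisfies the conditions of (P1) for $\st'$, and at the top those of (P2).
\item[(P5)] $u$ solves a datum on $\R\times\mS^1$.
\end{itemize}

\begin{defn}
Let $p,q$ be critical points of $\st$, let $x$ be an orbit of level $k'$ and $y$ an orbit of level $k$. The {\bf moduli spaces of hybrid type curves} are
\begin{align*}
\MM(p,y)&:=\{v\text{ solves (P1)}\mid\jet(v)\in\WW^u(p),\ v(+\infty)=y\},\\
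\MM(x,q)&:=\{u\text{ solves (P2)}\mid u(-\infty)=x,\ \jet(u)\in\WW^s(q)\}.
\end{align*}
\end{defn}

\subsection{The Fredholm problem and transversality}\label{fred}

We use maps of class $H^2$. The linearization of \eqref{eq} is an operator $D=\db+S:H^2\lo H^1$, where the matrix function $S$ vanishes near the boundary.

At a solution as in Section \ref{floer}, differentiating \eqref{eqw} gives
\begin{equation}\label{triangular}
dF(u)\,D\xi=(\db+\mu)\big(dF(u)\xi\big).
\end{equation}
So $D$ is block triangular. Its diagonal blocks are the linearized Floer operator of $X$ and the invertible, complex linear operator $\db+\mu$ on $\C^c$. Regularity, index and orientation of such cylinders are therefore the same in $U$ as in $X$. In particular the translation invariant operator at each orbit is invertible. This is the property of the orbits on which exponential convergence and gluing rest, see \cite{AD}.

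For an orbit $x$ we put
$$\iota(x):=2(Nl-cM)-|x| .$$

\begin{lem}\label{index}
Add to $D$ the linear boundary operators of one of the problems above, with values in the corresponding subspaces of $H^{3/2}(\mS^1,\C^N)$. The resulting operator is Fredholm. The expected dimensions of $\MM(p,y)$ and $\MM(x,q)$ are $\ind p-\iota(y)$ and $\iota(x)-\ind q$.
\end{lem}
\begin{proof}
On a finite cylinder, Fourier expansion shows that
\begin{equation}\label{model}
\xi\mapsto(\db\xi,\xi^-_{\rm bot},\xi^+_{\rm top})
\end{equation}
is onto. Its kernel is $\J_k$, where $k$ is the level used at the bottom. Patching a right inverse with the inverses at the orbits gives a parametrix in all cases except (P3) with $\lambda\neq0$.

In (P3) let $(\xi,\zeta)$ be a variation of $(u,v)$. Let $s_1$ be the top of the domain of $u$, and let $\chi(s)$ be a cut-off function, equal to $1$ near $s_1$ and supported where $S=0$. For $j<0$ the Fourier coefficients satisfy
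$$\xi_j(s_1)=\int_{-\infty}^{s_1}e^{j(s_1-s)}(\chi D\xi+\chi'\xi)_j\,ds .$$
Thus $\xi^-_{\rm top}$ is the sum of a bounded function of $D\xi$ and a compact function of $\xi$. The same holds for $\zeta^+_{\rm bot}$. Up to a compact operator, the operator for $\lambda$ is therefore the one for $\lambda=0$ followed by a unipotent automorphism of the target. So it is Fredholm.

Let $D_x$ be the operator $\xi\mapsto(D\xi,\xi^+_{\rm top})$ on a negative half cylinder with limit $x$. Its index depends only on the limit. A frame of $x^*TX$ compatible with $\Omega$, together with the columns of $dF^\dagger$, is homotopic to the standard frame of $\C^N$. So we can compute the index from the two diagonal blocks in \eqref{triangular}.

The block $\db+\mu$ contributes the modes $M\leq j<l$, that is $2c(l-M)$. The tangential block contributes $2nl-|x|$. For a small constant Hessian this is again a count of modes, and the general case follows by gluing. The sum is $\iota(x)$.

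Finally, gluing the operator of (P1) to $D_y$ gives a compact perturbation of \eqref{model}. So that operator has index $\dim_\R\J_k-\iota(y)$. The conditions on the jets have codimensions $\dim_\R\J_k-\ind p$ and $\ind q$.
\end{proof}

\begin{lem}\label{trans}
For generic $\nu$ the problems above are regular, provided that $\sigma\not\equiv0$ on each component of the domain. This remains true with constraints on the jets and in one-parameter families.
\end{lem}
\begin{proof}
By the Sard--Smale theorem it suffices to prove surjectivity when $\nu$ is allowed to vary. In a collar of the boundary we can solve $\db\xi=\alpha$ by Fourier series, with arbitrary jets and arbitrary values of the boundary operators. After cutting off, we see that a functional annihilating the range is determined by its values on those $\alpha$ which are supported in the interior. There it solves the adjoint Cauchy--Riemann equation. Since it also annihilates the variations $\sigma\dot\nu$, it vanishes on an open subset of each component. By the Carleman similarity principle \cite{FHS} it is zero.
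\end{proof}

We orient the moduli spaces by the method of \cite{FH}. The operators $D_x$ with a given limit form a convex set, so their determinant lines define one line $o_x$. It is the usual orientation line of $x$, because the boundary condition and the block $\db+\mu$ are complex linear. On compact domains we deform $S$ to zero and use the complex orientation. This applies to the coupled conditions of (P3) as well. Gluing, together with orientations of the $\WW^u(p)$, then orients all moduli spaces coherently. Below, $\pm$ denotes a sign depending only on the degree.

\subsection{Compactness}

The following estimate keeps solutions away from $\p U$, and keeps their jets away from the part of the boundary of $\Nc\setminus\inte\Ec$ which they could otherwise reach.

\begin{prop}\label{apriori}
Let $r_0$ be small, depending on $F$ and $K$, and let $r'$ be small, depending on $\st$. Then every component $u$ of a solution of {\rm(P1)--(P5)} has the following properties.
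\begin{enumerate}
\item $\|u(s)\|\leq|t|^{-K-1}$ for all $s$. At distance at least $1$ from the boundary,
$$|u|\leq|t|^{-K-1}\quad\text{and}\quad|F(u)|\leq|t|^\mu .$$
For each value of $|t|$ these inequalities define a compact subset of $U$.
\item The jet at a bottom circle has norm at most $\Lambda/2$, or $\Lambda'/2$ in {\rm(P4)}.
\item The jet at a top circle lies in $\inte\Nc$.
\end{enumerate}
\end{prop}
\begin{proof}
The last assertion of $(i)$ holds for small $r_0$, since $\mu>(d+1)(K+1)$.

{\bf Step 1: The bound for $u$.} Let $m<\infty$ be the supremum of $|\tilde u|$ over all points, of all components, at distance at least $1$ from the boundary. By \eqref{radial} and \eqref{weight}, the right hand side $E$ of \eqref{equ} satisfies
$$|E|\leq C(\eta m+C_\eta+1).$$
We apply Lemma \ref{linear} with $a=\tau$ and check the boundary terms in \eqref{full}. At the bottom of (P1) and (P4) the term vanishes. At the top of (P2) and (P4) it is at most $\rho^{1/2}\Lambda\leq1$. In (P3) the two weights agree on the common circle, so the matching conditions and \eqref{half} give
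\begin{align*}
\|P_{>-\tau_k}\tilde u_{\rm top}\|&\leq\|P_{>-\tau_k}\tilde v_{\rm bot}\|\leq C\|E\|_*,\\
\|P_{<-\tau_k}\tilde v_{\rm bot}\|&\leq\|P_{<-\tau_k}\tilde u_{\rm top}\|\leq C\|E\|_* .
\end{align*}
Choosing $\eta$ small, we bound $m$ and all $\|\tilde u(s)\|$ by a constant $C_1$ which depends only on $F$ and $K$. If $C_1(3r_0)^{1/2}\leq1$, then \eqref{weight} gives the bounds for $u$ in $(i)$. It follows from these and from $|\nu|\leq|t|^{2M}$ that
\begin{equation}\label{errw}
|\db\tilde w+\mu\tilde w|\leq C\sigma|t| .
\end{equation}

{\bf Step 2: Bottom circles.} In (P1) and (P3) the map $v$ is holomorphic on $\rho\leq|t|\leq r/3$. Step 1 on the outer circle gives $\sum|v_j|^2(r/3)^{2j}\leq(3/r)^{2K+2}$. Hence
\begin{equation}\label{cauchy}
|\jet(v)|\leq\Lambda/2,\qquad|v^+|\leq B\rho^l\quad\text{on }|t|=\rho .
\end{equation}
The same argument applies to (P4) with the data of $\st'$. This proves $(ii)$.

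In (P1) the jet lies in $\Nc$, so it is within $\rho^{l+K}$ of some $\gamma\in Z_k$. On $|t|=\rho$ we get $|\jet(v)-\gamma|\leq2\rho^l$. By \eqref{seam} and \eqref{cauchy} we conclude that $|\tilde w|\leq r$ on the bottom circle. In (P4) we obtain $|\tilde w|\leq r'$ there.

{\bf Step 3: Top circles.} Consider (P2), (P3) or (P4) and put $\gamma:=\jet(u)$. On the top circle $|\gamma|\leq\Lambda$ and $|u^+|\leq B\rho^l$, where in (P3) we use \eqref{cauchy}. We keep $\st$ fixed and let $r'\to0$. All limits in this step are uniform over the solutions.

On $3r'\leq|t|\leq\rho$ the map $u$ is holomorphic and $\varpi=|t|^{\tau_k}$. Step 1 on the inner circle gives $|u_j|\leq C_1(3r')^{-j-\tau_k}$. Therefore, on $|t|=\rho$,
$$|u^-|\leq2C_1\rho^{-\tau_k}(3r'/\rho)^{1/2}\lo0 .$$
Next we apply \eqref{half} to $\tilde w$, with $a\equiv-\mu$. The bottom term is zero or at most $r'$, by Step 2. The error \eqref{errw} is $O(r')$, since the datum has radius $r'$. So the modes $j<M$ of $F(u)$ on the top circle tend to zero.

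As $u^-\to0$, the same holds for $F(\gamma+u^+)$. But $F(\gamma+u^+)\equiv F(\gamma)$ modulo $t^M$, because $l=M+dK$. Thus the equations defining $Z_k$ tend to zero at $\gamma$. By compactness, the distance from $\gamma$ to $Z_k\cap\{|\cdot|\leq\Lambda\}$ tends to zero.

For small $r'$ this proves $(iii)$. We may also assume that this distance is at most $\rho^{l+K}$ and that $|u^-|\leq\rho^l$. Then \eqref{seam} gives $|\tilde w|\leq r$ on the top circle. In (P3) it gives the same bound on the bottom circle of $v$, since $v^-=\lambda u^-$.

{\bf Step 4: The bound for $F(u)$.} We now have $|\tilde w|\leq r_0$ on every boundary circle. By Lemma \ref{linear} and \eqref{errw}, $|\tilde w|\leq Cr_0$ at distance at least $1$ from the boundary. Here $C$ depends only on $F$ and $K$, and we require $Cr_0\leq1$.
\end{proof}

\begin{thm}\label{compact}
Under the assumptions of Proposition \ref{apriori}, the solutions of each of {\rm(P1)--(P5)} are compact in $C^\infty_{\rm loc}$, boundary included, up to breaking off Floer cylinders in $X$ at the infinite ends. This also holds for compact families of data. It holds for families in which an $s$-independent neck with $\sigma=1$ and $\nu=0$ becomes infinitely long, with additional breaking along the neck.
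\end{thm}
\begin{proof}
In the interior, Proposition \ref{apriori}$(i)$ and elliptic regularity for the semilinear equation \eqref{eq} bound all derivatives.

Near a top circle we use $u=u^-+\jet(u)+u^+$. By the bounds on the coefficients found above, $u^-$ is holomorphic and uniformly bounded on $|t|\geq\rho/2$. The term $u^+$ is $0$ or $\lambda v^+$, so it is holomorphic and uniformly bounded on $|t|\leq2\rho$. The jet is bounded. Hence $u$ extends holomorphically across the circle with uniform bounds. Bottom circles are treated in the same way.

It remains to bound the energy on an interval where $\sigma=1$, $\nu=0$ and $(\tau,h)$ is independent of $s$. Put
$$\mathcal A(x):=\int_{\mS^1}\Big(\tfrac12\langle-i\p_\theta x,x\rangle+\tfrac\tau2|x|^2+h(\theta,x)\Big)d\theta .$$
By \eqref{eq},
$$\frac{d}{ds}\mathcal A(u(s))=\int_{\mS^1}|\p_su|^2d\theta+\int_{\mS^1}\big\langle dF^\dagger\p_sF(u),(1-\Pi_u)(\tau u+\nabla h)+\mu V\big\rangle d\theta .$$
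The function $F(u)$ is uniformly bounded and is annihilated by $\db+\mu$. So its derivatives decay exponentially with the distance from the finite endpoints of the interval, and the last term has a uniformly bounded integral in $s$. Since $\mathcal A(u(s))$ is uniformly bounded, so is $\iint|\p_su|^2$. All orbits in $U$ lie in $X$ and are nondegenerate. The usual argument \cite{AD} now gives convergence to a broken curve.
\end{proof}

\subsection{Proof of the Main Theorem}

We write $\st'\prec\st$ if \eqref{nested} holds, $r'$ is small enough for Proposition \ref{apriori}, and the intersections defining $I$ are transverse. We grade the Floer complexes by $\iota$. For generic $\nu$, signed counts of the zero dimensional moduli spaces define
\begin{align*}
\Phi_\st&:C_*(\st)\lo CF(k),&p&\mapsto\sum_y\#\MM(p,y)\,y,\\
\Psi&:CF(k')\lo C_*(\st),&x&\mapsto\sum_q\#\MM(x,q)\,q .
\end{align*}
The closure of $\WW^u(p)$ misses $\p\Nc$, and that of $\WW^s(q)$ misses $\p\Ec$. By Proposition \ref{apriori}, $\jet(v)$ avoids $\p\Ec$ and $\jet(u)$ avoids $\p\Nc$. So by Theorem \ref{compact} these moduli spaces are compact up to breaking of Morse trajectories and Floer cylinders.

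Such breaking takes place in the finite dimensional flow or far from the boundary circles, so the standard gluing theorems \cite{schwarz}, \cite{AD} apply, as in \cite{hecht}. Hence the counts are finite, and $\Phi_\st$ and $\Psi$ are chain maps up to sign.

\begin{prop}\label{comp}
If $\st'\prec\st$, then on homology
$$\Phi_\st\circ\Psi=\pm\kappa\qquad\text{and}\qquad\Psi\circ\Phi_{\st'}=\pm I .$$
\end{prop}
\begin{proof}
Each deformation below gives a chain homotopy, by Lemma \ref{trans} and Theorem \ref{compact}.

{\bf Step 1.} Consider triples $(u,\ell,v)$, where $u$ solves (P2), $v$ solves (P1), and the negative gradient flow carries $\jet(u)$ to $\jet(v)$ in time $\ell\geq0$. The Morse function is less than $1$ at $\jet(u)$ and positive at $\jet(v)$. So the flow segment avoids $\p\Nc\cup\p\Ec$. As $\ell\to\infty$ the segment breaks, and the count is $\Phi_\st\circ\Psi$.

At $\ell=0$ we obtain solutions of (P3) with $\lambda=0$. All of them occur, since their jets lie in $\Nc\setminus\Ec$ by Proposition \ref{apriori}. Now let $\lambda$ run from $0$ to $1$. At $\lambda=1$ the maps $u$ and $v$ agree on $|t|=\rho$ and are holomorphic near this circle. So they are precisely the two halves of a solution of (P5) for the concatenated datum. The linearized problems correspond in the same way.

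Finally, we deform $\sigma$ linearly to $1$, keeping $|t|=r$ near $+\infty$, and deform $\nu$ to $0$ and $h$ to a generic continuation datum. This is a family of problems (P5) which ends with $\kappa$.

{\bf Step 2.} Join the rising datum of $\st'$ to the falling datum by a long neck, on which $|t|=r'$. This is a datum for (P4). We require the bottom jet to lie in $\WW^u(p')$ and the top jet in $\WW^s(q)$. When the neck is infinitely long, the count is $\Psi\circ\Phi_{\st'}$.

We shorten the neck until $\supp\sigma$ has length $2$. Then we scale $\sigma$ down to zero, keeping $|t|=r'$ at the midpoint of its support. All these data have radius $r'$. Proposition \ref{apriori}$(i)$ holds at $\sigma\equiv0$ too, so the family of equations is smooth near all its solutions.

For $\sigma\equiv0$ a solution is a holomorphic function of $t$ whose modes lie in $-k'\leq j<l$. It is thus an element of $\J_{k'}$ and equals both of its jets. So the moduli space is $\WW^u(p')\cap\WW^s(q)$. It is regular, because \eqref{model} is onto and the intersection is transverse. Its count is $I$.
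\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1: A fixed level.} Choose stages $\st_1\succ\st_2\succ\dots$ of level $k$ whose radii tend to zero. The pairs $(\Nc_i,\Ec_i)$ decrease to $(Z_k\cup\{\infty\},\{\infty\})$. All these pairs are compact and triangulable. By the continuity of \v Cech homology,
$$H^{BM}_*(Z_k)=\varprojlim_iH_*(\Nc_i,\Ec_i).$$
Write $\Phi_i:=\Phi_{\st_i}$, and let $\Psi_i$ and $I_i$ belong to $\st_{i+1}\prec\st_i$. Proposition \ref{comp} gives $\Phi_i\Psi_i=\pm\mathrm{id}$ and $\Psi_i\Phi_{i+1}=\pm I_i$. Hence also
$$\Phi_iI_i=\pm\Phi_{i+1},\qquad I_i\Psi_{i+1}=\pm\Psi_i .$$
For a homogeneous element $(\alpha_i)$ of the inverse limit put $\Theta_k\big((\alpha_i)\big):=\Phi_1\alpha_1$.

If this vanishes, then $\Phi_i\alpha_i=0$ for all $i$, and so $\alpha_i=\pm\Psi_i\Phi_{i+1}\alpha_{i+1}=0$. Conversely, let $\beta$ be a homogeneous Floer class. With suitable signs, $(\pm\Psi_i\beta)$ is an element of the inverse limit which is mapped to $\beta$. Thus $\Theta_k$ is bijective. By the definition of $\iota$ it is an isomorphism
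$$\Theta_k:H_{-j}(L^kX)\lo HF^j(k).$$

{\bf Step 2: Changing the level.} We choose the sequences of Step 1 for $k=K,K-1,\dots,0$ in this order. We arrange that the first stage $\st'$ of level $k-1$ and the first stage $\st$ of level $k$ satisfy $\st'\prec\st$. Then
$$\Phi_\st I=\pm\Phi_\st\Psi\Phi_{\st'}=\pm\kappa\,\Phi_{\st'} .$$
So $\Theta_{k-1}$ and $\Theta_k$ identify the push-forward along $Z_{k-1}\subset Z_k$ with $\pm\kappa$. We remove the signs by changing the $\Theta_k$ successively in each degree. Together with Proposition \ref{compare} this proves $(i)$.

{\bf Step 3: The direct limit.} The maximum of $|z-\Pi_zz|/|z|$ on $\p X_\varrho$ is a semialgebraic function of $\varrho$. It tends to zero by \eqref{radial}, so it is $O(\varrho^{-\delta})$ for some $\delta>0$. Along the Liouville flow $\psi^s$ we therefore have
$$\frac{d}{ds}\log|z|^2=\frac{|\Pi_zz|^2}{|z|^2}\in\big[1-O(|z|^{-2\delta}),\,1\big].$$
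Fix $\varrho_0$ such that this derivative is at least $\frac12$ for $|z|\geq\varrho_0$. On trajectories starting in $\p X_{\varrho_0}$ the error term has a uniformly bounded integral. So there is $C\geq1$, independent of $\varrho\geq\varrho_0$, with
$$\psi^s(X_{\varrho_0})\subset X_\varrho\subset\psi^{s+\log C}(X_{\varrho_0}),\qquad e^s=\varrho^2/\varrho_0^2 .$$
Fix a field and a degree $j$. Put $S^\varrho_a:=SH^j_{a\pi\varrho^2}(X_\varrho)$, $S_a:=S_a^{\varrho_0}$ and $A_k:=H_{-j}(L^kX)$. The transfer maps of these inclusions give homomorphisms $S^\varrho_a\lo S_{Ca}$ and $S_a\lo S^\varrho_{Ca}$. They commute with the continuation maps, and their compositions are continuation maps, see \cite{viterbo} and \cite{SZ}. We enlarge $C$ so that none of the numbers $C^{\pm1}\tau_k\pi\varrho_0^2$ is a Reeb period of $\p X_{\varrho_0}$.

Given $k$ and $K$ with $C^2\tau_k\leq\tau_K$, we apply $(i)$ with a large $\varrho$ and obtain
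$$\rk\big(S_{\tau_k/C}\to S_{C\tau_K}\big)\leq\rk(A_k\to A_K)\leq\rk\big(S_{C\tau_k}\to S_{\tau_K/C}\big).$$
All spaces here are finite dimensional. Letting first $K\to\infty$ and then $k\to\infty$ gives $\dim SH^j(X)=\dim H_{-j}(LX)$. Both dimensions are at most countable, so $(ii)$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{galois}]
The varieties \eqref{Z} for $X^g$, and the inclusions between them, are the conjugates by $g$ of those for $X$. For a prime $p$, Borel--Moore homology with coefficients in $\Z/p$ or in the $p$-adic integers agrees with its \'etale version, compatibly with proper push-forward \cite{sga}. It is therefore unchanged by conjugation.

A finitely generated abelian group is determined by its $p$-adic completions, so $H_*(L^kX;\Z)\cong H_*(L^kX^g;\Z)$. The ranks of the maps $H_*(L^kX)\to H_*(L^KX)$ over $\Z/p$ and $\mathbb Q_p$, and hence over every field, are the same for $X$ and $X^g$. So the direct limits have equal dimensions. Now apply Theorem \ref{main}.
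\end{proof}

\end{document}
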